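# Two Dimensional Insulators with Unscreened Coulomb Repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two dimensional band insulator keeps a unique ground state and a volume independent spectral gap when a weak, unscreened $1/r$ repulsion is switched on. Its Hall conductance remains quantized. The gap is also stable in any dimension $d$, for every repulsion $r^{-\alpha}$ with $\alpha>\max\{0,d-2\}$. The interaction is cut into scales, and each scale is controlled by its moments in the ground state of the preceding ones.

### Table of Contents

- §I Introduction
- §II Scales
- §III Norms
- §IV A Single Scale
- §V The Gap
- §VI The Hall Conductance
- Appendix A: Some Standard Locality Estimates
- References
- Notation

## I. Introduction

We study electrons in a $d$–dimensional crystal. The model is determined by

- the positions $\mathbf r_1,\dots,\mathbf r_m\in[0,1)^d$, not necessarily distinct, of the orbitals in a unit cell,
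- a $\mathbb Z^d$–periodic Hermitian hopping matrix $h$ of finite range, whose Bloch matrices $h(k)$ have no spectrum in $(-\Delta,\Delta)$, where $\Delta>0$,
- ionic charges $b_1,\dots,b_m$, whose sum is the rank $\nu$ of the negative spectral projection $\pi(k)$ of $h(k)$,
- a periodic, self-adjoint, particle number conserving interaction $W$ of finite range,
- an exponent $\alpha>\max\{0,d-2\}$.

The norm $|\cdot|$ may come from any inner product on $\mathbb R^d$, so the Bravais lattice is arbitrary. A layer of electrons with the physical Coulomb repulsion has $d=2$ and $\alpha=1$.

Let $\Lambda=\mathbb Z^d/L\mathbb Z^d$ and $\mathbb T=\mathbb R^d/L\mathbb Z^d$, with $L$ large compared to the ranges of $h$ and $W$. The orbital $x=(\mathbf x,a)\in\Lambda\times\{1,\dots,m\}$ has annihilation operator $c_x$ and charge $q_x=c_x^*c_x-b_a$. In distances, and as the argument of a function, $x$ stands for $\mathbf x+\mathbf r_a\in\mathbb T$. Set $v(x)=|x|^{-\alpha}$ for $x\ne0$, $v(0)=0$, and
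$$
v_{\rm per}(x)=\sum_{n\in\mathbb Z^d}\Big[\tfrac12v(Ln+x)+\tfrac12v(Ln-x)-v(Ln)\Big].\tag{I.1}
$$
The sum converges absolutely and gives the usual periodic potential, up to a constant. The Hamiltonian is
$$
H=H_0+\lambda W+\lambda V,\qquad H_0=\sum_{x,y} h_{xy}c_x^*c_y,\qquad V=\tfrac12\sum_{x,y}v_{\rm per}(x-y)\,q_xq_y .
$$
It acts on the neutral subspace $\mathcal H_L=\{\sum_xq_x=0\}$ of Fock space. Throughout, $0\le\lambda\le1$, and $C$ denotes constants that depend only on the data listed above.

**Theorem I.1** *There are constants $\lambda_0>0$ and $C$, independent of $L$, such that for $0\le\lambda\le\lambda_0$ the lowest eigenvalue $E$ of $H$ is simple and is separated from the rest of the spectrum by at least $\Delta-C\lambda\ge\Delta/2$.*

Write $T=H_0+\lambda W=\sum M$ as a sum of monomials, coefficients included. Let $\mathbf d_M\in\mathbb Z^d$ be the sum of the cell coordinates of the creation operators in $M$, minus that of the annihilation operators, computed in a local lift. The current is $J=i\sum\mathbf d_MM$. Let $\Psi$ be the ground state, and let $G$ be $(H-E)^{-1}$ on $\Psi^\perp$ and zero on $\Psi$. For $d=2$, Kubo's Hall conductance and the Chern number are
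$$
\sigma_L=\frac i{L^2}\Big(\langle J_1\Psi,G^2J_2\Psi\rangle-\langle J_2\Psi,G^2J_1\Psi\rangle\Big),\qquad
{\rm Ch}=\frac i{2\pi}\int_{[0,2\pi]^2}{\rm tr}\,\pi(k)\big[\partial_1\pi(k),\partial_2\pi(k)\big]\,dk .
$$

**Theorem I.2** *Let $d=2$ and $0\le\lambda\le\lambda_0$. For every $\mu<\alpha/4$ there is a constant $C_\mu$ such that*
$$
\big|\sigma_L-\tfrac1{2\pi}{\rm Ch}\big|\le C_\mu L^{-\mu}.
$$

**Remark I.3**

(i) The sign of $\lambda$ matters. If $\alpha<d$ and $0<\nu<m$, piling up the electrons in one part of the torus makes $V$ of order $L^{2d-\alpha}$. For $\lambda<0$ the energy per cell is therefore unbounded as $L\to\infty$.

(ii) We do not treat the endpoint $\alpha=d-2$, which includes Coulomb forces in a three dimensional crystal. Nor do we treat disorder.

Stability of the free fermion gap was proved in [H, DS, K]. The general theory for spin systems is in [BHM, BH, MZ], and power law interactions are considered in [LL, TW]. All of these results need an absolutely summable interaction, which means at least $\alpha>d$. We know of no earlier stability theorem for these models with $\alpha\le d$.

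Assuming a gap, quantization of the flux averaged Hall conductance is due to [NTW, AS]. For short range interactions the average was removed in [HM, BBDF], again assuming a gap. For weak short range interactions, [GMP] proves quantization without that assumption. Theorem I.2 requires neither screening, nor a gap hypothesis, nor an average.

Our strategy resembles the treatment of the first scale in [FKT]. There, a kernel of infinite $L^1$ norm is cut into scales. One slice has no energy cutoff, and is nevertheless treated as an insulator. After Wick ordering, all that is needed is a bound on moments (the integral bound) and a separate bound on decay (the contraction bound).

Here we slice the interaction instead of the covariance. Per block of side $\rho$, the slice of scale $\rho$ has norm $\rho^{2d-\alpha}$, so the slices have no common energy cutoff. But the $f$–sum rule shows that the slice has size only $\rho^{d-2-\alpha}$ on a gapped ground state. Wick ordering separates off a term of that size, and what remains is positive.

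The Grassmann expansions of [FKT] do not see the sign of $\lambda$, so by Remark I.3.i we work with operators. We use the doubling trick of [H], quasi-adiabatic continuation [HW, BMNS], and the relative boundedness argument of [BH, MZ].

The scales and their moments are the subject of §II. Decay is treated in §III. In §IV we add one scale to an insulator. The two theorems are proved in §V and §VI. A table of notation follows the references.

## II. Scales

We use a smooth version of the decomposition of [FL]. Fix a radial function $0\le f\in C_0^\infty(\mathbb R^d)$, supported in the open unit ball and normalized so that
$$
\int_0^\infty\rho^{-\alpha-1}(f*f)(x/\rho)\,d\rho=|x|^{-\alpha}.
$$
Fix $0<R_0\le1$ such that distinct positions in the infinite crystal are at least $2R_0$ apart.

**Definition II.1** For $z\in\mathbb T$ and $\rho\ge R_0$, the smeared charge is
$$
Q_{z,\rho}=\sum_xf_{z,\rho}(x)\,q_x,\qquad f_{z,\rho}(x)=\sum_{n\in\mathbb Z^d}f\Big(\frac{x+Ln-z}\rho\Big).
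$$
The interaction with cutoff $R\ge3$ is the operator on Fock space
$$
V_R=\tfrac12\int_{R_0}^Rd\rho\;\rho^{-\alpha-d-1}\int_{\mathbb T}dz\;Q_{z,\rho}^2=\tfrac12\sum_{x,y}v_R(x-y)\,q_xq_y ,
$$
where $v_R(x)=\sum_n\int_{R_0}^R\rho^{-\alpha-1}(f*f)\big((x+Ln)/\rho\big)\,d\rho$. The potential $v_R$ has range at most $2R$.

**Lemma II.2** *Let $u_0=(f*f)(0)R_0^{-\alpha}/\alpha$. On $\mathcal H_L$, the operators $V_R$ increase to $V+\frac{u_0}2\sum_{|x-y|=0}q_xq_y$ as $R\to\infty$.*

**Proof:** If $x$ is a difference of two positions, then
$$
v(x)=\int_{R_0}^\infty\rho^{-\alpha-1}(f*f)(x/\rho)\,d\rho-u_01_{x=0}.
$$
Insert this in (I.1). For fixed $x$, the absolute values of the second differences of $(f*f)(\cdot/\rho)$ sum to $O(\rho^{d-2})$. So the sum and the integral may be exchanged, and
$$
v_{\rm per}(x)=\lim_{R\to\infty}\big(v_R(x)-v_R(0)\big)+u_0-u_01_{x\in L\mathbb Z^d}.
$$
Constants in the potential do not contribute on $\mathcal H_L$. ∎

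**Conventions II.3**

(i) We subtract the on-site term of Lemma II.2 from $W$. This does not change $J$. With $H_R=T+\lambda V_R$, we then have $H=\lim_{R\to\infty}H_R$ on $\mathcal H_L$.

(ii) For $\theta\in\mathbb R^d$, set $T^\theta=\sum e^{i\theta\cdot\mathbf d_M/L}M$. The twist translates the Bloch matrices in $k$ and preserves periodicity, ranges and the norms of the monomials. Everything in §§II–V holds for $T^\theta$, uniformly in $\theta$. We suppress $\theta$ until §VI.

For a function $\chi$ on $\mathbb T$, define $\delta_M(\chi)$ by $\big[\sum_x\chi(x)q_x,M\big]=\delta_M(\chi)M$. Since $M$ conserves particle number, $|\delta_M(\chi)|$ is at most $C$ times the supremum of $|\nabla\chi|$ near $M$.

**Lemma II.4**

*(i) $\|Q_{z,\rho}\|\le C\rho^d$ and $|\delta_M(f_{z,\rho})|\le C/\rho$. At most $C\rho^d$ monomials have $\delta_M(f_{z,\rho})\ne0$.*

*(ii) For all $\xi\in\mathbb T$ and $1\le i\le d$, $\ \sum_M\big|\delta_M\big(\partial_iv_R(\xi-\cdot)\big)\big|\le C$.*

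**Proof:** (i) We have $|\nabla f_{z,\rho}|\le C/\rho$. For $\rho\le L$ this holds because boundedly many translates overlap. For $\rho>L$ it follows by Poisson summation, since the zero mode has no gradient. The other claims follow from the support of $f$.

(ii) The function $\partial_i[(f*f)(\cdot/\rho)]$ has gradient $O(\rho^{-2})$ and is supported in a ball of radius $2\rho$. Summing over all lifts of the monomials to $\mathbb R^d$ gives the bound $C\int_{R_0}^\infty\rho^{-\alpha-1}\rho^{d-2}\,d\rho<\infty$. ∎

The next proposition is our integral bound. Its proof is the sum rule argument of [F], applied twice.

**Proposition II.5** *Assume that $H_R$ has a unique ground state $\Psi$ in Fock space, that $\Psi\in\mathcal H_L$, and that the gap is at least $\Delta/2$. Then, for all $z$ and all $\rho\ge R_0$,*
$$
\|Q_{z,\rho}^2\Psi\|\le C\rho^{d-2}.
$$

**Proof:** Write $Q=Q_{z,\rho}$, and let $\langle\cdot\rangle$ be the expectation in $\Psi$. By uniqueness, $\langle q_{(\mathbf x,a)}\rangle$ is independent of $\mathbf x$. By neutrality, its sum over $a$ vanishes. By Poisson summation, $\sum_{\mathbf x\in\Lambda}f_{z,\rho}(\mathbf x+\mathbf r_a)=\rho^d\int f+O(1/\rho)$. Hence $|\langle Q\rangle|\le C/\rho$.

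Let $F$ be a real polynomial and $\delta=\delta_M(f_{z,\rho})$. Since $QM=M(Q+\delta)$,
$$
\big[F(Q),[F(Q),M]\big]=\big(F(Q)-F(Q-\delta)\big)\,M\,\big(F(Q+\delta)-F(Q)\big).
$$
The operator $V_R$ commutes with $Q$. So the gap and Lemma II.4.i give
$$
\tfrac\Delta2\,{\rm Var}\,F(Q)\le-\tfrac12\big\langle\big[F(Q),[F(Q),H_R]\big]\big\rangle\le C\rho^d\sup_{|\delta|\le C/\rho}\big\|\big(F(Q+\delta)-F(Q)\big)\Psi\big\|^2 .
$$
Taking $F(Q)=Q$ yields $\langle Q^2\rangle\le C\rho^{d-2}$. Taking $F(Q)=Q^2$ then yields
$$
{\rm Var}\,Q^2\le C\rho^{d-2}\big(\langle Q^2\rangle+\rho^{-2}\big)\le C\rho^{2(d-2)}.
$$
Finally, $\|Q^2\Psi\|^2={\rm Var}\,Q^2+\langle Q^2\rangle^2$. ∎

## III. Norms

We adjoin an uncharged spectator $c'_x$ to each orbital and set
$$
H_0'=-\sum_{x,y} h_{xy}{c'_x}^*c'_y,\qquad\tilde H_R=H_R+H'_0 .
$$
Let $\gamma$ run over the Majorana generators of the doubled algebra, normalized by $\gamma^2=1$. In distances, $\gamma$ stands for its position. All operators below are even or odd, and $[A,B\}$ is the graded commutator.

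The map $A\mapsto\frac12(A\pm\gamma A\gamma)$, with the upper sign for even $A$, deletes the Majorana monomials that contain $\gamma$. Let $\mathbb E_{z,r}$ be the product of these maps over all $\gamma$ with $|\gamma-z|\ge r$. It projects onto the operators supported in the open ball $B(z,r)$. It is a contraction, it preserves positivity of even operators, and
$$
\|A-\mathbb E_{z,r}A\|\le\sum_{|\gamma-z|\ge r}\|[A,\gamma\}\|.\tag{III.1}
$$

**Definition III.1** A *profile* is a pair $\mathfrak l=(\ell,p)$ with $\ell\ge3$ and $p\ge1$. Set
$$
\varphi_{\mathfrak l}(r)=e^{-(r/\ell)^{1/p}},\qquad
\|A\|_{z,\mathfrak l}=\|A\|+\sup_{r\ge\ell}\frac{\|A-\mathbb E_{z,r}A\|}{\varphi_{\mathfrak l}(r)} .
$$
This norm is nonincreasing in $\ell$ and in $p$. An even unitary $U$ is *$\mathfrak l$–local* if $\|U\gamma U^*\|_{\gamma,\mathfrak l}\le2$ and $\|U^*\gamma U\|_{\gamma,\mathfrak l}\le2$ for all $\gamma$.

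**Convention III.2** We write $\mathfrak l^+=(\ell^+,p^+)$ for a profile of the form
$$
\ell^+=\ell\,(Cp\log\ell)^{Cp},\qquad p^+=p+C,\tag{III.2}
$$
with a sufficiently large constant $C$ that is independent of $\mathfrak l$ and may change between occurrences. As $\log\ell^+\le(Cp\log\ell)^2$, a bounded number of such enlargements is again of the form (III.2).

The following rules are proved in Appendix A.

**Lemma III.3**

*(i) If $\|A\|\le a$ and $\|[A,\gamma\}\|\le C\ell^Ca\,\varphi_{\mathfrak l}(|\gamma-z|)$ for all $\gamma$, then $\|A\|_{z,\mathfrak l^+}\le2a$.*

*(ii) $\|[A,B\}\|\le C\|A\|_{z,\mathfrak l}\,\|B\|_{y,\mathfrak l}\;\varphi_{\mathfrak l}(|y-z|/2)$.*

*(iii) If $U$ and $U'$ are $\mathfrak l$–local, then $UU'$ is $\mathfrak l^+$–local and $\|UAU^*\|_{z,\mathfrak l^+}\le2\|A\|_{z,\mathfrak l}$.*

*(iv) If $U$ is a product of $n$ unitaries that are $\mathfrak l$–local, then*
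$$
\|(1-\mathbb E_{z,r})(UAU^*)\|\le C(n+1)(r+\ell^+)^d\;\varphi_{\mathfrak l}\big(\tfrac r{n+1}\big)^{1/2}\,\|A\|_{z,\mathfrak l}.
$$

*(v) If $e^{itS}$ is $\mathfrak l$–local for $|t|\le1$ and $|k(t)|\le Ce^{-\sqrt{|t|}}$, then*
$$
\Big\|\int k(t)\,e^{itS}Ae^{-itS}\,dt\Big\|_{z,\mathfrak l^+}\le C\|A\|_{z,\mathfrak l}.
$$

*(vi) Let $S_z(t)$, $z\in\Lambda$, be even, self-adjoint and continuous in $t$, with $\|S_z(t)\|_{z,\mathfrak l}\le(\ell^+)^{-d}$. Then the evolution generated by $\sum_zS_z(t)$ over a time at most one is $\mathfrak l^+$–local.*

The usual Lieb–Robinson bound [LR] has a rate proportional to $\sum_y|v_R(x-y)|$, which grows with $R$ when $\alpha\le d$. We avoid this by following the electric field together with the neutral bilinears. The result takes the place of the contraction bound.

**Proposition III.4** *For $|t|\le1$, $e^{it\tilde H_R}$ is $(R,1)^+$–local.*

**Proof:** Negative times are treated in the same way as positive ones, so let $0\le t\le1$. Fix $\gamma$ and set
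$$
A(t)=e^{it\tilde H_R}Ae^{-it\tilde H_R},\qquad D_t(A)=\|[A(t),\gamma\}\|,\qquad\omega(\xi)=e^{-|\xi-\gamma|/R}.
$$
Then $D_t(AB)\le D_t(A)\|B\|+\|A\|D_t(B)$.

Suppose that $A$ contains no spectators and that $[\lambda V_R,A]=\Xi A$ with $\Xi$ even and self-adjoint. The derivative of $[A(t),\gamma\}$ is the sum of $i\,\Xi(t)[A(t),\gamma\}$ and of terms of total norm at most $D_t([T,A])+\|A\|D_t(\Xi)$. The first term generates left multiplication by a unitary. Hence
$$
D_t(A)\le D_0(A)+\int_0^t\Big(D_s([T,A])+\|A\|\,D_s(\Xi)\Big)\,ds.\tag{III.3}
$$
Let $\Phi(\xi)=\lambda\sum_yv_R(\xi-y)q_y$. Up to real constants, $\Xi=\Phi(x)-\Phi(y)$ for $A=c_x^*c_y$, and $\Xi=-\Phi(x)$ for $A=c_x$. For $A=\partial_i\Phi(\xi)$ we have $\Xi=0$. Define
$$
\beta(t)=\max_{x,y}\frac{D_t(c_x^*c_y)}{(\omega(x)+\omega(y))\,e^{2|x-y|}},\qquad
\varepsilon(t)=\sup_{\xi\in\mathbb T}\ \max_i\frac{D_t(\partial_i\Phi(\xi))}{\omega(\xi)} .
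$$

The commutator $[T,c_x^*c_y]$ is a polynomial, of bounded degree and with bounded coefficients, in the bilinears $c_{x'}^*c_{y'}$ with $x',y'$ within distance $C$ of $\{x,y\}$. The weight of each such pair is at most $C$ times that of $(x,y)$. Integrating $\nabla\Phi$ along a shortest segment gives
$$
D_t\big(\Phi(x)-\Phi(y)\big)\le C|x-y|\,e^{|x-y|}\,\omega(x)\,\varepsilon(t).
$$
So (III.3) yields $\beta(t)\le\beta(0)+C\int_0^t(\beta+\varepsilon)$.

Next,
$$
[T,\partial_i\Phi(\xi)]=-\lambda\sum_M\delta_M\big(\partial_iv_R(\xi-\cdot)\big)M .
$$
Only monomials within distance $2R+C$ of $\xi$ contribute, and these obey $D_t(M)\le C\beta(t)\omega(\xi)$. By Lemma II.4.ii, $\varepsilon(t)\le\varepsilon(0)+C\int_0^t\beta$. As $\beta(0)+\varepsilon(0)\le CR^d$, Gronwall's inequality gives $\beta(t)\le CR^d$.

Since $\sum_y|v_R(x-y)|\le CR^d$, it follows that $D_t(\Phi(x))\le CR^{2d}\omega(x)$. Now apply (III.3) to $c_x$, and Gronwall's inequality to $\max_xD_t(c_x)/\omega(x)$. This gives $D_t(c_x)\le CR^{2d}\omega(x)$. The spectators obey the same bound, by the last step with $H'_0$ in place of $T$ and with $\Xi=0$. The claim follows from Lemma III.3.i. ∎

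## IV. A Single Scale

Let $\Omega$ be the state in which all physical orbitals are filled and all spectators are empty. The operator
$$
\mathcal N=\sum_x\big(c_xc_x^*+{c'_x}^*c'_x\big)
$$
counts the deviations from $\Omega$. For a ball $B$, let $\mathcal N_B$ be the part of the sum with $x\in B$, and let $\Pi_B$ be the projection onto its kernel. This is a minimal projection in the algebra of $B$. Therefore
$$
1-\Pi_B\le\mathcal N_B,\qquad\|A\Pi_B\|=\|A\Omega\|\quad\text{for }A\text{ supported in }B.\tag{IV.1}
$$

**Definition IV.1** An even self-adjoint operator $S$ is *$(g,\mathfrak l)$–insulating* if there are an $\mathfrak l$–local unitary $U$ and a number $E$ with
$$
U^*SU\,\Omega=E\,\Omega,\qquad U^*SU-E\ge g\,\mathcal N .
$$
For $g>0$, the vector $U\Omega$ is then the unique ground state, and the gap is at least $g$.

**Lemma IV.2** *$H_0+H'_0$ is $(\Delta,(C,1))$–insulating.*

**Proof:** Let $\pi$ be the negative spectral projection of $h$ on the torus. Its kernel decays exponentially, uniformly in $L$, because $\pi(k)$ is analytic in a strip. The one particle unitary $\begin{pmatrix}\pi&1-\pi\\1-\pi&\pi\end{pmatrix}$ conjugates $1\oplus0$ to $\pi\oplus(1-\pi)$, which is the negative spectral projection of $h\oplus(-h)$. Let $U$ be its second quantization. Then $U\mathcal NU^*$ counts particles and holes, each of which has energy at least $\Delta$. ∎

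The next lemma is our form of Wick ordering. Splitting a local term with a local vacuum projection is standard, see [BHM]. What matters here is that the large part stays positive.

**Lemma IV.3** *Let $A\ge0$ be even, with $\|A\Omega\|\le s$ and $\|A\|_{z,\mathfrak l}\le C\ell^Cs$ for some $s>0$. Then $A=A^\circ+K$, with even self-adjoint operators that obey*
$$
A^\circ\ge0,\qquad A^\circ\Omega=0,\qquad\|K\|_{z,\mathfrak l^+}\le6s .
$$

**Proof:** Choose $1\le u\le C\log\ell$ with $\|A\|_{z,\mathfrak l}\le e^us$. Put $r=\ell u^p$, $A_0=\mathbb E_{z,r}A$ and $\Pi=\Pi_{B(z,r)}$. Then $A_0\ge0$ and $\|A-A_0\|\le s$. By (IV.1), $\|A_0\Pi\|\le2s$. Set
$$
A^\circ=(1-\Pi)A_0(1-\Pi),\qquad K=(A-A_0)+\Pi A_0+(1-\Pi)A_0\Pi .
$$
Then $\|K\|\le5s$. If $r'=\ell(2u)^pt^p$ with $t\ge1$, then
$$
\|K-\mathbb E_{z,r'}K\|=\|A-\mathbb E_{z,r'}A\|\le se^{u-2ut}\le se^{-t}.\qquad∎
$$

**Lemma IV.4** *Let $F_z$, $z\in\Lambda$, be even and self-adjoint, with $F_z\Omega=0$ and $\|F_z\|_{z,\mathfrak l}\le a$. Then $\pm\sum_zF_z\le a(\ell^+)^d\mathcal N$.*

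**Proof:** Fix $z$. For $n\ge1$, let $B_n=B(z,\ell n^p)$ and
$$
F^{(n)}=(1-\Pi_{B_n})\,(\mathbb E_{z,\ell n^p}F_z)\,(1-\Pi_{B_n}),\qquad F^{(0)}=0 .
$$
By (IV.1), $\|(\mathbb E_{z,\ell n^p}F_z)\Pi_{B_n}\|\le ae^{-n}$, so that $\|F_z-F^{(n)}\|\le3ae^{-n}$. The self-adjoint operator $F^{(n)}-F^{(n-1)}$ is annihilated by $\Pi_{B_n}$. Hence
$$
\pm\big(F^{(n)}-F^{(n-1)}\big)\le Cae^{-n}\mathcal N_{B_n}.
$$
Summing over $n$ and $z$ gives the bound $Ca\,\ell^d\sum_nn^{pd}e^{-n}\,\mathcal N\le a(\ell^+)^d\mathcal N$. ∎

We recall quasi-adiabatic continuation. By [BMNS, §2] there is an even function $w\ge0$ with $\int w=1$ and $w(t)\le Ce^{-2\sqrt{|t|}}$, whose Fourier transform is supported in $[-\Delta/4,\Delta/4]$. Let $k(t)={\rm sgn}(t)\int_{|t|}^\infty w$. For a self-adjoint $S$, set
$$
\mathcal F(A)=\int w(t)\,e^{itS}Ae^{-itS}\,dt,\qquad\mathcal G(A)=\int k(t)\,e^{itS}Ae^{-itS}\,dt .
$$
Integration by parts gives
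$$
i[S,\mathcal G(A)]=\mathcal F(A)-A.\tag{IV.2}
$$
Suppose that $S$ has a unique ground state $\Psi$, with projection $P$, and a gap larger than $\Delta/4$. Then
$$
\mathcal F(A)\Psi=\langle\Psi,A\Psi\rangle\,\Psi,\qquad\dot P=i[\mathcal G(\dot S),P].\tag{IV.3}
$$
The first identity follows from the support of the Fourier transform of $w$. The second, for a differentiable family $S$, follows from the first, from (IV.2) and from first order perturbation theory.

**Theorem IV.5** *Let $S$ be $(g,\mathfrak l)$–insulating, with $g\le\Delta$ and ground state $\Psi$. Let $S'=S+\sum_{z\in\Lambda}A_z$ with even operators $A_z\ge0$. Assume that, for some $s>0$,*

*(a) $\|A_z\Psi\|\le s$,*

*(b) $\|A_z\|_{z,\mathfrak l}\le\ell^{d+\alpha+2}s$,*

*(c) $e^{itS'}$ is $\mathfrak l$–local for $|t|\le1$.*

*If $g'=g-s(\ell^+)^d\ge\Delta/2$, then $S'$ is $(g',\mathfrak l^+)$–insulating.*

**Proof:** We enlarge the profile a bounded number of times. The constant in the definition of $g'$ is chosen last. Since $s(\ell^+)^d\le\Delta$, this ensures the hypothesis of Lemma III.3.vi whenever we use it.

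Let $U$ be the unitary associated with $S$. By Lemma III.3.iii, Lemma IV.3 applies to $U^*A_zU$. Conjugating back, we obtain $A_z=A_z^\circ+K_z$ with
$$
A_z^\circ\ge0,\qquad A_z^\circ\Psi=0,\qquad\|K_z\|_{z,\mathfrak l^+}\le Cs .
$$
Put $K=\sum_zK_z$ and $S_\tau=S'-(1-\tau)K$ for $0\le\tau\le1$. Then $S_0=S+\sum_zA_z^\circ$ is $(g,\mathfrak l)$–insulating, with the same $U$ as $S$.

The unitary $e^{-itS'}e^{itS_\tau}$ is generated by $-(1-\tau)e^{-itS'}Ke^{itS'}$. By (c) and Lemma III.3.iii,vi, it follows that $e^{itS_\tau}$ is $\mathfrak l^+$–local for $|t|\le1$. Let $\mathcal F_\tau$ and $\mathcal G_\tau$ be the maps associated with $S_\tau$. By Lemma III.3.v,
$$
\|\mathcal F_\tau(K_z)\|_{z,\mathfrak l^+}+\|\mathcal G_\tau(K_z)\|_{z,\mathfrak l^+}\le Cs .
$$
Define $Y_\tau$ by $\dot Y_\tau=i\,\mathcal G_\tau(K)Y_\tau$ and $Y_0=U$. By Lemma III.3.iii,vi, $Y_\tau$ is $\mathfrak l^+$–local. By (IV.2),
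$$
\frac d{d\tau}\,Y_\tau^*S_\tau Y_\tau=\sum_zY_\tau^*\mathcal F_\tau(K_z)Y_\tau .\tag{IV.4}
$$

Let $[0,\tau_*]\subset[0,1]$ be the largest interval on which the two lowest eigenvalues of $S_\tau$, counted with multiplicity, differ by at least $\Delta/3$. On this interval, (IV.3) shows that $Y_\tau\Omega$ is the ground state of $S_\tau$, and that $\Omega$ is an eigenvector of each summand in (IV.4). Subtract the eigenvalues, apply Lemma IV.4 and integrate. With $E_\tau$ the ground state energy, the result is
$$
Y_\tau^*S_\tau Y_\tau-E_\tau\ge\big(g-s(\ell^+)^d\big)\,\mathcal N\qquad\text{for }0\le\tau\le\tau_* .
$$
So the gap at $\tau_*$ is at least $\Delta/2$. By continuity of the eigenvalues, $\tau_*=1$. ∎

## V. The Gap

**Theorem V.1** *There is a $\lambda_0>0$ such that, for $0\le\lambda\le\lambda_0$ and all $L$ and $R$, the operator $H_R$ has a unique ground state in Fock space. It lies in $\mathcal H_L$, and the gap is at least $\Delta-C\lambda\ge\Delta/2$.*

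**Proof:** Since $\alpha>d-2$, we can fix $\eta>0$ with
$$
\kappa=\alpha+2-d(1+\eta)^2>0 .
$$
For a large $R_1$, set $R_{j+1}=R_j^{1+\eta}$ for $j\ge1$. Define
$$
H^{(0)}=H_0+H'_0,\qquad H^{(j)}=\tilde H_{\min\{R,R_j\}}\quad(j\ge1).
$$

Each step below enlarges a profile a bounded number of times. Let $C_1$ be a constant for which (III.2) covers the total enlargement. It does not depend on $j$ or on $R_1$. Put $p_j=1+C_1j$ and $\mathfrak l_j=(R_{j+1},p_j)$. As $\log R_{j+1}=(1+\eta)^j\log R_1$, we can fix $R_1$ so large that
$$
(C_1p_j\log R_{j+1})^{C_1p_j}\le R_{j+1}^\eta\qquad\text{for all }j\ge0.\tag{V.1}
$$
We also take $R_1$ larger than the constant in Lemma IV.2. With a large constant $C_2$, set
$$
s_0=C_2\lambda R_1^d,\qquad s_j=C_2\lambda R_j^{-\alpha-2}\quad(j\ge1),\qquad g_j=\Delta-\sum_{i<j}s_iR_{i+2}^d .
$$
For $j\ge1$ we have $s_jR_{j+2}^d=C_2\lambda R_j^{-\kappa}$, which is summable. Hence $g_j\ge\Delta-C\lambda\ge\Delta/2$ for all $j$, provided $\lambda_0$ is small.

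We prove by induction on $j$, for all $0\le\lambda\le\lambda_0$ at once, that $H^{(j)}$ is $(g_j,\mathfrak l_j)$–insulating. For $j=0$, and also for $\lambda=0$, this is Lemma IV.2.

Assume the claim for $j$. We may suppose that $\lambda>0$ and $R_j<R$. Up to a constant, $H^{(j+1)}-H^{(j)}=\sum_{z\in\Lambda}A_z$, where
$$
A_z=\frac\lambda2\int_{R_j}^{\min\{R,R_{j+1}\}}d\rho\;\rho^{-\alpha-d-1}\int_{z+[0,1)^d}dy\;Q_{y,\rho}^2 .
$$
For $j=0$ we add $\lambda(W_z+\|W_z\|)$ to $A_z$, where $W=\sum_zW_z$ is a decomposition into self-adjoint local terms. In all cases $A_z$ is positive and supported in $B(z,CR_{j+1})$. By Lemma II.4.i, $\|A_z\|\le C_2\lambda R_{j+1}^d$.

We check the hypotheses of Theorem IV.5, with $s=s_j$ and the profile $\mathfrak l_j^+$. Hypothesis (b) follows from the bounds just stated, and (c) is Proposition III.4. For $j=0$, the norm bound also gives (a).

Let $j\ge1$. The spectators decouple, so the induction hypothesis says that $H_{R_j}$ has a unique ground state, with gap at least $\Delta/2$, for every coupling in $[0,\lambda_0]$. Its particle number is an integer that depends continuously on the coupling. It is therefore $\nu L^d$, and Proposition II.5 applies. It gives
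$$
\|A_z\Psi\|\le C\lambda\int_{R_j}^\infty\rho^{-\alpha-d-1}\rho^{d-2}\,d\rho\le s_j ,
$$
which is (a).

By Theorem IV.5 and (V.1), $H^{(j+1)}$ is $(g_{j+1},\mathfrak l_{j+1})$–insulating. This completes the induction. For large $j$ we have $H^{(j)}=\tilde H_R$. Neutrality of the ground state of $H_R$ follows by the same continuity argument. ∎

**Proof of Theorem I.1:** Restrict $H_R$ to the finite dimensional space $\mathcal H_L$ and let $R\to\infty$. The two lowest eigenvalues converge to those of $H$. ∎

## VI. The Hall Conductance

Let $d=2$. We restore the twist and write $H_\infty=H$. For $R\le\infty$, let $E_R(\theta)$, $\Psi_R(\theta)$ and $P_R(\theta)$ be the ground state energy, vector and projection of $H_R(\theta)$ on $\mathcal H_L$. With $\partial_i=\partial/\partial\theta_i$, the adiabatic curvature is
$$
\varkappa_R(\theta)=i\,{\rm tr}\,P_R\,[\partial_1P_R,\partial_2P_R].
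$$
Since $\partial_iH=J_i/L$ at $\theta=0$, first order perturbation theory gives $\sigma_L=\varkappa_\infty(0)$.

Let $X=\sum_x\mathbf x\,c_x^*c_x$, with cell coordinates in $(-L/2,L/2]^2$, and set
$$
\hat H_R(\theta)=e^{-i\theta\cdot X/L}H_R(\theta)\,e^{i\theta\cdot X/L}.
$$
In $\hat H_R$, only the monomials that cross the boundary of this square depend on $\theta$. They carry phases $e^{i\theta\cdot n}$ with $n\in\mathbb Z^2$. So $\hat H_R$ and $E_R$ are $2\pi\mathbb Z^2$–periodic.

The first two lemmas adapt the arguments of [NTW, AS] and [BBDF]. The third deals with the scales comparable to $L$, for which locality gives no information.

**Lemma VI.1** *The average of $\varkappa_R$ over $[0,2\pi]^2$ is $\frac1{2\pi}{\rm Ch}$.*

**Proof:** The conjugation changes the Berry connection by a multiple of $\langle X\rangle\cdot d\theta$. Every cell contains $\nu$ particles on average, so $\langle X\rangle$ is independent of $\theta$. Thus $\varkappa_R$ is also the curvature of the ground state line bundle of the periodic family $\hat H_R$, and $\frac1{2\pi}\int\varkappa_R$ is an integer. It is continuous in $\lambda\in[0,\lambda_0]$, hence constant.

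At $\lambda=0$ the ground state is a Slater determinant. Then $\varkappa_R$ is $L^{-2}$ times the sum of $i\,{\rm tr}\,\pi(k)[\partial_{k_1}\pi(k),\partial_{k_2}\pi(k)]$ over the dual lattice shifted by the twist. Its integral over $\theta$ is $2\pi\,{\rm Ch}$. ∎

**Lemma VI.2** *Let $0<\epsilon<1$ and $R=L^{1-\epsilon}$. Then $\varkappa_R(0)=\frac1{2\pi}{\rm Ch}+O(L^{-N})$ for every $N$.*

**Proof:** Call a quantity negligible if it is $O(L^{-N})$ for every $N$, uniformly in $\theta$. Write $L\,\partial_iH_R=\sum_zj_{i,z}$ as a sum of translates of a local operator. By (IV.3) and translation invariance,
$$
\varkappa_R=i\big\langle[\mathcal G(\partial_1H_R),\mathcal G(\partial_2H_R)]\big\rangle=i\sum_{z\in\Lambda}\big\langle[\mathcal G(j_{1,0}),\mathcal G(j_{2,z})]\big\rangle .
$$
By Proposition III.4 and Lemma III.3.v, $\mathcal G$ maps local operators to operators that are bounded in the profile $(R(C\log R)^C,C)$. By Lemma III.3.ii, the terms with $z\notin[-L/4,L/4]^2$ are negligible.

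Evaluate the remaining terms using $\hat H_R$. The conjugation acts on each orbital separately, so it does not affect the locality bounds. The currents that occur are now independent of $\theta$. The operator $\partial_i\hat H_R$ is a sum of $O(L)$ bounded local terms, at distance at least $L/C$ from these currents.

Differentiate with respect to $\theta_i$. By (IV.3), the derivative of the state produces a commutator with $\mathcal G(\partial_i\hat H_R)$. It is negligible by Lemma III.3.ii. The derivative of $\mathcal G(j)$ is controlled by Duhamel's formula,
$$
\big\|\partial_i\big(e^{it\hat H_R}je^{-it\hat H_R}\big)\big\|\le|t|\sup_{|t'|\le|t|}\big\|\big[\partial_i\hat H_R,\,e^{it'\hat H_R}je^{-it'\hat H_R}\big]\big\| .
$$
For $|t|\le L^{\epsilon/2}$ this is negligible by Lemma III.3.iv. For larger $|t|$ it is at most $CL|t|$, whose integral against $|k(t)|$ over that range is negligible.

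So $\varkappa_R$ is constant on $[0,2\pi]^2$ up to a negligible error. Now apply Lemma VI.1. ∎

**Lemma VI.3** *If $L^2R^{-\alpha-2}\le1$, then $|\varkappa_\infty-\varkappa_R|\le C\,(L^2R^{-\alpha-2})^{1/4}$.*

**Proof:** Since $H_R\le H_\infty$, the gap, the variational principle and Proposition II.5 give
$$
\tfrac\Delta2\|P_\infty-P_R\|^2\le\big\langle\Psi_\infty,(H_R-E_R)\Psi_\infty\big\rangle\le E_\infty-E_R\le\big\langle\Psi_R,(H_\infty-H_R)\Psi_R\big\rangle\le CL^2R^{-\alpha-2}\tag{VI.1}
$$
for all $\theta$.

We next bound two derivatives of $P_R$, for any $R\le\infty$, and drop the subscript. There are $O(L^2)$ monomials, so the second derivatives of $H(\theta)$ have norm at most $C$. Let $\theta_*$ minimize the periodic function $E$. Using $\Psi(\theta_*)$ as a trial state, and $\nabla E(\theta_*)=0$, we get $E(\theta)\le E(\theta_*)+C|\theta-\theta_*|^2$. By periodicity, $E(\theta)\le E(\theta_*)+C$ everywhere.

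If $e_i$ is a coordinate vector, then $E(\theta_*)\le H(\theta\pm e_i)\le H(\theta)\pm\partial_iH(\theta)+C$. Hence
$$
\pm\partial_iH\le H-E+C .
$$
With $Z=(H-E+1)^{1/2}$, this says $\|Z^{-1}(\partial_iH)Z^{-1}\|\le C$. On the circle $|\zeta-E|=\Delta/4$, the gap gives $\|Z(\zeta-H)^{-1}Z\|\le C$. Differentiating $P=\frac1{2\pi i}\oint(\zeta-H)^{-1}d\zeta$ twice now yields
$$
\|\partial_iP\|+\|\partial_i^2P\|\le C .
$$

Apply Landau's inequality $\|F'\|_\infty^2\le4\|F\|_\infty\|F''\|_\infty$ to $F=P_\infty-P_R$ along coordinate lines. By (VI.1),
$$
\|\partial_i(P_\infty-P_R)\|\le C\,(L^2R^{-\alpha-2})^{1/4}.
$$
The projections have rank one, so the lemma follows from the definition of $\varkappa_R$. ∎

**Proof of Theorem I.2:** We may assume that $\mu>0$ and that $L$ is large. Choose $\epsilon>0$ with $\alpha-\epsilon(\alpha+2)\ge4\mu$ and set $R=L^{1-\epsilon}$. Then $L^2R^{-\alpha-2}\le L^{-4\mu}$. Combine Lemmas VI.2 and VI.3. ∎

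## Appendix A: Some Standard Locality Estimates

We prove Lemma III.3. Write $\varphi=\varphi_{\mathfrak l}$. For all $r\ge0$,
$$
\|A-\mathbb E_{z,r}A\|\le C\|A\|_{z,\mathfrak l}\,\varphi(r),\qquad
\sum_{|\gamma-z|\ge r}\varphi\big(|\gamma-z|-r\big)^{1/2}\le C(r+\ell^+)^d.\tag{A.1}
$$
The second bound follows by summing over the shells $\ell n^p\le|\gamma-z|-r<\ell(n+1)^p$.

**(i)** By (III.1) and (A.1), $\|A-\mathbb E_{z,r}A\|\le a\,e^{b}\varphi(r)^{1/2}$ for some $0\le b\le(Cp\log\ell)^2$. For $r=\ell(2+2b)^pu^p$ with $u\ge1$, this is at most $ae^{-u}$.

**(ii)** Put $r=|y-z|/2$. The operators $\mathbb E_{z,r}A$ and $\mathbb E_{y,r}B$ have disjoint supports, so their graded commutator vanishes. Now use (A.1).

**(iii)** We have $\|[UAU^*,\gamma\}\|=\|[A,U^*\gamma U\}\|$. Apply (ii) and then (i). For the product, take $A=U'\gamma'U'^*$ with $\gamma'$ a generator, and $a=1$. The inverse of the product is treated in the same way.

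**(iv)** Put $b=r/(n+1)$. Let $A'$ be supported in $B(z,r')$ with $r'\le r$, and let $U_1$ be $\mathfrak l$–local. For $|\gamma-z|\ge r'$,
$$
\|[U_1A'U_1^*,\gamma\}\|\le C\|A'\|\,\varphi(|\gamma-z|-r').
$$
By (III.1) and (A.1),
$$
\|(1-\mathbb E_{z,r'+b})(U_1A'U_1^*)\|\le C(r+\ell^+)^d\varphi(b)^{1/2}\|A'\| .
$$
Start from $\mathbb E_{z,b}A$. Conjugate by the $n$ factors one at a time, and after each factor project onto a ball whose radius is larger by $b$. The norm never increases, and the final operator is supported in $B(z,r)$. Adding the $n+1$ errors gives the claim.

**(v)** Let $u\ge1$. The times $|t|>4u^2$ contribute an operator of norm at most $Ce^{-u}\|A\|$. For the other times, apply (iv) with $n+1\le6u^2$ and $r=6\ell(2b)^pu^{p+2}$, where $b=(Cp\log\ell)^2$. Then $\varphi(r/(n+1))^{1/2}\le e^{-bu}$. The logarithm of the prefactor in (iv) is at most $C\big(p\log(bu)+\log\ell^+\big)$. This is at most $(b-1)u$ if the constant in $b$ is large. So the tail at radius $r$ is at most $Ce^{-u}\|A\|_{z,\mathfrak l}$.

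**(vi)** Let $a$ bound $\|S_z(t)\|_{z,\mathfrak l}$. Telescoping with the maps $\mathbb E_{z,\ell n^p}$ gives $S_z=\sum_{n\ge1}S_{z,n}$, where $S_{z,n}$ is even, self-adjoint, supported in $B(z,\ell n^p)$, and of norm at most $Cae^{-n}$. Let $Y$ be the evolution. The Lieb–Robinson iteration [LR, HK, NSY] gives
$$
\|\{Y^*\gamma Y,\gamma'\}\|\le2\sum_{N\ge0}\frac{2^N}{N!}\sum_{\rm chains}\ \prod_{i=1}^N\sup_t\|S_{z_i,n_i}(t)\| .
$$
A chain consists of $N$ of these balls, such that consecutive balls intersect, the first contains $\gamma$ and the last contains $\gamma'$. The term $N=0$ is present only if $\gamma=\gamma'$.

For every chain, $|\gamma-\gamma'|\le2\ell\big(\sum_in_i\big)^p$. Given the radii, and with $n_0=1$, there are at most $C\ell^d(n_{i-1}n_i)^{pd}$ choices for each successive centre $z_i$. Hence
$$
\|\{Y^*\gamma Y,\gamma'\}\|\le2\,\varphi\big(|\gamma-\gamma'|/2\big)^{1/2}\exp\Big(Ca\,\ell^d\sum_{n\ge1}n^{2pd}e^{-n/2}\Big).
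$$
The exponent is at most one when $a\le(\ell^+)^{-d}$. Exchanging $\gamma$ and $\gamma'$ gives the same bound for $Y\gamma Y^*$. Now apply (i), with the profile $(2^{p+1}\ell,p)$. ∎

## References

[AS] J. Avron, R. Seiler, **Quantization of the Hall conductance for general, multiparticle Schrödinger Hamiltonians**, Phys. Rev. Lett. 54 (1985).

[BBDF] S. Bachmann, A. Bols, W. De Roeck, M. Fraas, **Quantization of conductance in gapped interacting systems**, Ann. Henri Poincaré 19 (2018).

[BH] S. Bravyi, M. Hastings, **A short proof of stability of topological order under local perturbations**, Commun. Math. Phys. 307 (2011).

[BHM] S. Bravyi, M. Hastings, S. Michalakis, **Topological quantum order: stability under local perturbations**, J. Math. Phys. 51 (2010).

[BMNS] S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, **Automorphic equivalence within gapped phases of quantum lattice systems**, Commun. Math. Phys. 309 (2012).

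[DS] W. De Roeck, M. Salmhofer, **Persistence of exponential decay and spectral gaps for interacting fermions**, Commun. Math. Phys. 365 (2019).

[F] R. Feynman, **Atomic theory of the two-fluid model of liquid helium**, Phys. Rev. 94 (1954).

[FKT] J. Feldman, H. Knörrer, E. Trubowitz, **Single Scale Analysis of Many Fermion Systems, Part 2: The First Scale**, Rev. Math. Phys. 15 (2003).

[FL] C. Fefferman, R. de la Llave, **Relativistic stability of matter I**, Rev. Mat. Iberoamericana 2 (1986).

[GMP] A. Giuliani, V. Mastropietro, M. Porta, **Universality of the Hall conductivity in interacting electron systems**, Commun. Math. Phys. 349 (2017).

[H] M. Hastings, **The stability of free Fermi Hamiltonians**, J. Math. Phys. 60 (2019).

[HK] M. Hastings, T. Koma, **Spectral gap and exponential decay of correlations**, Commun. Math. Phys. 265 (2006).

[HM] M. Hastings, S. Michalakis, **Quantization of Hall conductance for interacting electrons on a torus**, Commun. Math. Phys. 334 (2015).

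[HW] M. Hastings, X.-G. Wen, **Quasiadiabatic continuation of quantum states**, Phys. Rev. B 72 (2005).

[K] T. Koma, **Stability of the spectral gap for lattice fermions**, preprint (2020).

[LL] M. Lapa, M. Levin, **Stability of ground state degeneracy to long-range interactions**, J. Stat. Mech. (2023).

[LR] E. Lieb, D. Robinson, **The finite group velocity of quantum spin systems**, Commun. Math. Phys. 28 (1972).

[MZ] S. Michalakis, J. Zwolak, **Stability of frustration-free Hamiltonians**, Commun. Math. Phys. 322 (2013).

[NSY] B. Nachtergaele, R. Sims, A. Young, **Lieb–Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems**, Contemp. Math. 717 (2018).

[NTW] Q. Niu, D. Thouless, Y.-S. Wu, **Quantized Hall conductance as a topological invariant**, Phys. Rev. B 31 (1985).

[TW] S. Teufel, T. Wessel, **Lieb–Robinson bounds, automorphic equivalence and LPPL for long-range interacting fermions**, preprint (2025).

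## Notation

| Symbol | Meaning | Where defined |
|---|---|---|
| $\mathcal H_L$ | neutral subspace | §I |
| $T=\sum M$ | finite range part of $H$ | §I, Conventions II.3 |
| $Q_{z,\rho}$ | charge smeared on scale $\rho$ | Definition II.1 |
| $V_R$, $H_R$ | interaction and Hamiltonian with cutoff $R$ | Definition II.1, Conventions II.3 |
| $\delta_M(\chi)$ | change of $\sum_x\chi(x)q_x$ caused by $M$ | before Lemma II.4 |
| $\tilde H_R$ | $H_R$ together with the spectators | §III |
| $\mathbb E_{z,r}$ | projection onto operators in $B(z,r)$ | §III |
| $\lVert\cdot\rVert_{z,\mathfrak l}$ | norm measuring localization at $z$ | Definition III.1 |
| $\mathfrak l^+$ | enlarged profile | Convention III.2 |
| $\Omega$, $\mathcal N$, $\Pi_B$ | reference state, excitation number, local vacuum projection | §IV |
| $\mathcal F$, $\mathcal G$ | filtered time averages | before (IV.2) |
| $\varkappa_R$ | adiabatic curvature | §VI |
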